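\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Kzero}{\mathrm{K}_0}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Mult}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title[Torsion and classification]{Torsion and the classification of simple separable nuclear C*-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a simple separable nuclear non-elementary C*-algebra of stable rank one, and let $A_0$ be a non-unital hereditary sub-C*-algebra with continuous scale. It is shown that $A$ has finite nuclear dimension if, and only if, the group $\Kzero(\Mult(A_0))$ has no element of order two. This group is always divisible, and for unital $A$ the radius of comparison is the radius of its torsion subgroup. It follows that the Jiang--Su algebra embeds unitally in every unital algebra of this class, and that the tensor product of any two unital algebras of this class has finite nuclear dimension.
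\end{abstract}

\maketitle

\section{Introduction}

Elliott and Niu \cite{EN16} (see also \cite{EGLN}) classified the simple separable KK-contractible C*-algebras of finite nuclear dimension. The last hypothesis is common to the general classification theorems for simple C*-algebras. By the recent solution of the Toms--Winter conjecture (\cite{EHSSTW}, \cite{OAI1}), it is equivalent, for simple separable nuclear non-elementary algebras, to $\Z$-stability, and to almost unperforation of the Cuntz semigroup.

This hypothesis has been regarded as lying outside K-theory, even in the case of stable rank one. Indeed, building on \cite{Vil}, Toms \cite{Toms} found a simple AH algebra of stable rank one which is not $\Z$-stable, but which agrees with a classifiable algebra on all continuous homotopy invariant functors. In this paper it is shown that, in stable rank one, the hypothesis is K-theoretical after all. It suffices to apply $\Kzero$ to a multiplier algebra, and the only obstruction is torsion.

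\begin{Theorem}[Theorem \ref{main}]
Let $A$ be a simple separable nuclear non-elementary C*-algebra of stable rank one. Let $A_0\subset A$ be a non-unital hereditary sub-C*-algebra with continuous scale (one always exists), and let $p$ be any prime. The following are equivalent:
\begin{enumerate}
\item $A$ has finite nuclear dimension;
\item $\Kzero(\Mult(A_0))$ is torsion free;
\item $\Kzero(\Mult(A_0))$ has no element of order $p$.
\end{enumerate}
\end{Theorem}

Conditions (2) and (3) concern an abstract group, with no reference to order or traces. The UCT is not assumed. For the Razak--Jacelon algebra $\W$, one obtains the following characterization.

\begin{Corollary}[Corollary \ref{cor-W}]
A simple separable nuclear KK-contractible C*-algebra $A$ of stable rank one and with continuous scale is isomorphic to $\W$ if, and only if, $\Kzero(\Mult(A))$ is totally ordered.
\end{Corollary}

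The torsion also measures the failure of regularity exactly: its radius is the radius of comparison (Theorem \ref{radius}). Behind these statements is a divisibility theorem (Theorem \ref{div}), which holds with or without regularity and has two further consequences.

\begin{Theorem}[Theorems \ref{embed} and \ref{tensor}]
The Jiang--Su algebra embeds unitally in every simple separable unital non-elementary C*-algebra of stable rank one. The tensor product of two nuclear algebras of this kind has finite nuclear dimension.
\end{Theorem}

Moreover, such a nuclear algebra absorbs $\Z$ exactly when the unital embeddings of $\Z$ in its matrix algebras are unique up to approximate unitary equivalence (Theorem \ref{main}).

The strategy is as follows. In stable rank one, a self-adjoint matrix can be perturbed to a Jacobi matrix with invertible off-diagonal entries, and a short spectral interval of such a matrix is dominated by a single coordinate. This produces many Cuntz classes with arbitrarily small boundary. They generate a Riesz group, which is $\Kzero(\Mult(A_0))$. In this group one can divide with a small remainder, and an infinite sum in the Cuntz semigroup removes the remainder. Hence an element with a positive multiple is the sum of a positive element and a torsion element.

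Let us indicate the closest earlier work. Riesz interpolation in the Cuntz semigroup is due to Antoine, Perera, Robert, and Thiel \cite{APRT}. Realization of ranks in stable rank one is due to Thiel \cite{Thiel}. Fu \cite{Fu} proved the tracial counterpart of Lemma \ref{gap}; here the error has to be small in the Cuntz order, which is a stronger requirement when comparison fails. Division with a small remainder goes back to Zhang's halving theorem in real rank zero \cite{Zhang}, and Lemma \ref{jacobi} adapts the Householder reduction of linear algebra. The $\Kzero$-groups of multiplier algebras were studied in real rank zero by Goodearl \cite{Good}, and in the presence of comparison by Lin and Ng \cite{LN}. The embedding of $\Z$ is known in real rank zero \cite{ER}, and fails for general simple algebras \cite{DHTW}. Elliott and Niu proved $\Z$-stability of tensor squares for the C*-algebras of minimal homeomorphisms \cite{EN17}.

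Two problems are not settled here: the algebras with non-zero torsion are not classified, and KK-contractibility is not replaced by the vanishing of the K-groups.

\section{The reduction to continuous scale}

Throughout the paper, $A$ is a simple separable non-elementary C*-algebra of stable rank one. Nuclearity is not used before Section \ref{sec-clas}. The following facts about $\Cu(A)$ will be used.

\begin{enumerate}
\item[(C1)] For countably generated Hilbert $A$-modules, $[E]\le[F]$ if and only if $E$ is isomorphic to a closed submodule of $F$, and $[E]=[F]$ if and only if $E\cong F$ (Theorem 3 of \cite{CEI}).
\item[(C2)] If $x+z\ll y+z$, then $x\ll y$ (\cite{RW}).
\item[(C3)] If $x'\ll x\le y$, then $x'+v\le y\le x+v$ for some $v$ (\cite{RW}).
\item[(C4)] If $x_i\le y_j$, $i,j=1,2$, then there is $z$ with $x_i\le z\le y_j$, $i,j=1,2$ (\cite{APRT}).
\item[(C5)] Given $n$ and finitely many non-zero $e_i$, there is $e\ne0$ with $ne\ll e_i$ for all $i$. If $x\ll y$ and $e\neq0$, then $x\le ne$ for some $n$.
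\item[(C6)] If $x$ is not compact and $x'\ll x$, then $x'+e\ll x$ for some $e\neq0$.
\end{enumerate}
Here $x$ is compact if $x\ll x$. Property (C5) follows from simplicity and Glimm's halving lemma. Property (C6) holds since $0$ is a limit point of the spectrum of any representative of $x$. By (C2), summands of compact elements are compact.

By separability and (C5), there is a sequence $(f_n)$ of non-zero elements of $\Cu(A)$ such that each non-zero element dominates $f_n$ for all large $n$. Fix such a sequence.

\begin{lem}\label{jacobi}
Let $D$ be a unital C*-algebra of stable rank one, let $a\in\M_n(D)$ be self-adjoint, and let $\eps>0$. There are a self-adjoint $b\in\M_n(D)$ with $\|a-b\|<\eps$ and a unitary $U\in\M_n(D)$ such that, with $J=U^*bU$, the element $(J-\lambda)^2+e_{11}$ is invertible for every $\lambda\in\mathbb R$.
\end{lem}

\begin{proof}
Let us show by induction on $n$ that $J$ can be made tridiagonal, with invertible entries $c_k=J_{k+1,k}$, using a unitary of the form $U=1\oplus U'$. The case $n=1$ is trivial. For $n>1$, write
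$$a=\begin{pmatrix}a_{11}&v^*\\ v&a'\end{pmatrix}.$$
After a small perturbation, the first entry of the column $v$ is invertible. Then $v=w|v|$ with $|v|$ invertible and $w^*w=1$. By cancellation of projections, $w$ is the first column of a unitary $V\in\M_{n-1}(D)$, and $V^*v$ is the column $(|v|,0,\dots,0)$. Apply the induction hypothesis to $V^*a'V$. The resulting unitary fixes this column, which completes the induction.

For $\xi\in D^n$, set $\eta=(J-\lambda)\xi$. Then
$$\xi_{k+1}=(c_k^*)^{-1}\big(\eta_k-c_{k-1}\xi_{k-1}-(J_{kk}-\lambda)\xi_k\big),\quad 1\le k<n,$$
where $c_0\xi_0=0$. So $\xi$ is recovered linearly from $\eta$ and $\xi_1$; that is, $L_1(J-\lambda)+L_2e_{11}=1$ for some $L_1,L_2\in\M_n(D)$. The conclusion follows.
\end{proof}

\begin{lem}\label{gap}
Let $x'\ll x$ and $e\ne0$ in $\Cu(A)$. There are $y',y$ such that
$$x'\ll y'\ll y\ll x\quad\text{and}\quad y\le y'+e.$$
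\end{lem}

\begin{proof}
Choose $x'\ll x_1\ll x_2\ll x$. Let $B\subset A\otimes\mathcal K$ be the hereditary sub-C*-algebra generated by a representative of $e$. One has $x_2\le ne$ for some $n$, so by (C1), $x_2$ is represented in $\M_n(B)$. Functional calculus gives a positive contraction $a\in\M_n(B)$ with
$$x_1\le[(a-\tfrac78)_+]\quad\text{and}\quad[a]\le x_2.$$
Apply Lemma \ref{jacobi} with $D=\tilde B$ and $\eps=\frac18$, and choose $\delta>0$ with $(J-\frac12)^2+e_{11}\ge\delta$. Choose $0<\eta<\frac18$ with $\eta^2<\delta/2$. The scalar part of $b$ has norm less than $\frac18$, so continuous functions vanishing on $[-\frac18,\frac18]$ take $b$ and $J$ into $\M_n(B)$. Set
$$y'=[(b-\tfrac12)_+]\quad\text{and}\quad y=[(b-\tfrac12+\eta)_+].$$
If $c\le d$ are self-adjoint, then $c_+^3\le c_+d_+c_+$, and so $c_+\precsim d_+$. Since $a-\frac78\le b-\frac12$ and $b-\frac12+\eta\le a$, one has $x_1\le y'\ll y\le x_2$.

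Let $g\ge0$ be a continuous function which is non-zero exactly on $(\frac12-\eta,\frac12+\eta)$. Then $y\le y'+[g(b)]=y'+[g(J)]$, and
$$g(J)e_{11}g(J)\ge g(J)\big(\delta-(J-\tfrac12)^2\big)g(J)\ge\tfrac\delta2\, g(J)^2.$$
Therefore $[g(J)]\le[e_{11}g(J)^2e_{11}]\le e$, as desired.
\end{proof}

\begin{defn}
An element $x\in\Cu(A)$ is \emph{continuous} if $x\ll x+e$ for every $e\ne0$. Denote by $P$ the set of continuous elements which are not compact.
\end{defn}

Sums of continuous elements are continuous, and so are their summands, by (C2). A non-unital hereditary sub-C*-algebra of $A$ has continuous scale \cite{Lin} exactly when the class of a strictly positive element belongs to $P$. Only this form of the definition will be used.

\begin{prop}\label{dense}
If $x'\ll x$, then there is a continuous element $c$ with $x'\ll c\ll x$.
\end{prop}

\begin{proof}
Repeated use of Lemma \ref{gap} gives
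$$x'\ll y_1'\ll y_2'\ll\cdots\ll y_2\ll y_1\ll x,\qquad y_n\le y_n'+f_n.$$
Set $c=\sup y_n'$. Given $e\neq0$, choose $n$ with $f_n\ll e$. Then $c\le y_n\le y_n'+f_n\ll c+e$.
\end{proof}

\begin{lem}\label{small}
An infinite sum of non-zero elements of $\Cu(A)$ is not compact. Every non-zero element of $\Cu(A)$ dominates an element of $P$. In particular, $A$ has a non-unital hereditary sub-C*-algebra with continuous scale.
\end{lem}

\begin{proof}
If $z=\sum w_i$ is compact, then $z=w_1+\cdots+w_n$ for some $n$. So $w_{n+1}+z\ll z$, and $w_{n+1}=0$ by (C2).

Given $x\ne0$, choose non-zero continuous elements $c_n\le f_n$ with $2c_1\le x$ and $2c_{n+1}\le c_n$. Then $z=\sum c_n$ satisfies $z\le x$ and $z\le c_1+\cdots+c_n+f_n$. Given $e\neq0$, choose $n$ with $2f_n\ll e$. Then $z\ll z+2f_n\le z+e$, since $\sum_{i>n}c_i\le c_n$ and $c_1+\cdots+c_n+c_n$ is continuous. So $z\in P$. The last statement follows from (C1).
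\end{proof}

\section{The $\Kzero$-group of the multiplier algebra}

\begin{lem}\label{cancel}
Let $x,y\in\Cu(A)$ with $x$ not compact.
\begin{enumerate}
\item If $x\le y+e$ for all $e\ne0$, then $x\le y$.
\item If $x+z\le y+z$ for some continuous $z$, then $x\le y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x'\ll x$. In (1), choose $e\neq0$ with $x'+e\ll x$. Then $x'+e\ll y+e$, and $x'\ll y$ by (C2). In (2), one has $x'+z\ll x+z+e\le y+e+z$ for each $e\ne0$. So $x'\ll y+e$, and (1) applies.
\end{proof}

\begin{lem}\label{subtract}
Let $x$ be continuous and let $y\in P$. If $x+e\le y$ for some $e\ne0$, then $x+z=y$ for some $z\in P$.
\end{lem}

\begin{proof}
Let $f\ne0$. Choose $g\neq0$ with $3g\le e$ and $4g\le f$, and a non-zero continuous $c\ll g$. Since $x+2c\ll x+3g\le y$, by (C3) there is $v$ with
$$x+2c+v\le y\le x+3g+v.$$
As $y\ll y+g$, Proposition \ref{dense} gives a continuous $v_0\le v$ with $y\le x+4g+v_0$. Then $w=v_0+c$ is non-zero and continuous, and
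$$x+w+c\le y\le x+w+f.$$
Thus $x+w$ again satisfies the hypothesis of the lemma. Repeating this step with $f=f_1,f_2,\dots$, one obtains non-zero elements $w_n$ such that $z=\sum w_n$ satisfies $x+z\le y\le x+z+f_n$ for all $n$. By Lemma \ref{cancel}, $x+z=y$. The element $z$ is continuous, being a summand of $y$, and it is not compact, by Lemma \ref{small}.
\end{proof}

Denote by $G$ the Grothendieck group of the monoid of continuous elements, and by $\bar x\in G$ the class of $x$. By Lemma \ref{cancel}, the map $P\cup\{0\}\to G$ is injective. Let us identify $P\cup\{0\}$ with its image, and take it as the positive cone of $G$. In particular, equations and inequalities between positive elements of $G$ also hold in $\Cu(A)$.

For continuous $x$ and $y$, one has
\begin{equation}\label{order}
\bar x<\bar y\quad\text{if and only if}\quad x+e\le y\ \text{ for some } e\ne0.
\end{equation}
Indeed, if $\bar x+w=\bar y$ with $w\in P$, then $x+w\le y$ by Lemma \ref{cancel}. For the converse, add an element of $P$ to both $x$ and $y$, and apply Lemma \ref{subtract}.

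By (C5), every $g>0$ is an order unit of $G$. Moreover, given $n$ and finitely many $g_i>0$, there is $e>0$ with $ne<g_i$ for all $i$.

\begin{prop}\label{K0}
The ordered group $G$ has Riesz interpolation. If $A_0\subset A$ is any non-unital hereditary sub-C*-algebra with continuous scale, then $\Kzero(\Mult(A_0))\cong G$ as ordered groups.
\end{prop}

\begin{proof}
Let $a_i\le b_j$ in $G$, $i,j=1,2$. If one of these is an equality, the common value interpolates. Otherwise, after a translation, all four elements belong to $P$, and $a_i+2e\le b_j$ in $\Cu(A)$ for some $e\neq0$. By (C4), there is $m$ with $a_i+2e\le m\le b_j$. Since $a_i+e\ll m$ if $e$ is chosen to be continuous, there is a continuous $c$ with $a_i+e\le c\ll m$. By (C6) and \eqref{order}, $a_i<\bar c<b_j$.

Set $E=\overline{A_0A}$ and $u=[E]\in P$. Then $\M_n(\Mult(A_0))$ is the algebra of adjointable operators on $E^n$. Two projections are Murray--von Neumann equivalent exactly when their ranges are isomorphic. So, by (C1), the Murray--von Neumann semigroup of $\Mult(A_0)$ is the monoid of summands of multiples of $u$ in $\Cu(A)$. These summands are continuous. Conversely, if $x$ is continuous, then $x+u\le nu$ for some $n$, and $x$ is a summand of $nu$ by Lemma \ref{subtract}. The positive cones agree by \eqref{order}.
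\end{proof}

\section{A divisibility theorem}

\begin{lem}\label{sort}
Let $e\ge a_1\ge\cdots\ge a_k\ge0$ and $e\ge b\ge0$ in $G$. Then there are $e\ge b_1\ge\cdots\ge b_{k+1}\ge0$ such that
$$a_1+\cdots+a_k+b=b_1+\cdots+b_{k+1}.$$
\end{lem}

\begin{proof}
The case $k=0$ is trivial. If $k\ge1$, interpolation gives $c$ with
$$0,\ a_1+b-e\ \le\ c\ \le\ a_1,\ b.$$
Set $b_1=a_1+b-c$. Then $e\ge b_1\ge a_1\ge c$. Apply induction to $a_2,\dots,a_k$ and $c$, with $b_1$ in the place of $e$.
\end{proof}

\begin{lem}\label{remainder}
Let $g\ge0$ and $e>0$ in $G$, and let $N\ge2$. There is $h\ge0$ with
$$0\le g-Nh\le(N-1)e.$$
\end{lem}

\begin{proof}
By Riesz decomposition, $g$ is a finite sum of elements of $[0,e]$. Let us show that each partial sum has the form
$$Nh+a_1+\cdots+a_{N-1},\qquad h\ge0,\quad e\ge a_1\ge\cdots\ge a_{N-1}\ge0.$$
This holds for the empty sum. On adding $b\in[0,e]$, use Lemma \ref{sort} to rewrite $a_1+\cdots+a_{N-1}+b$ as a decreasing sum $b_1+\cdots+b_N$. Then replace $h$ by $h+b_N$, and $a_i$ by $b_i-b_N$.
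\end{proof}

\begin{thm}\label{div}
Let $g>0$ in $G$. For each $N\ge1$, there is $h>0$ with $Nh=g$. In particular, $G$ is divisible. Moreover, if $g\le Le$ with $e>0$, and $N\ge L$, then $h$ can be chosen with $h\le e$.
\end{thm}

\begin{proof}
One may assume that $N\geq 2$. Set $r_0=g$. Given $r_{n-1}>0$, choose $e_n>0$ with $e_n<r_{n-1}$ and with $Ne_n\le f_n$ in $\Cu(A)$. Lemma \ref{remainder}, applied to $r_{n-1}-e_n$ and $e_n$, gives $h_n\ge0$ such that $r_n:=r_{n-1}-Nh_n$ satisfies $e_n\le r_n\le Ne_n$. Thus, in $\Cu(A)$,
$$g=N(h_1+\cdots+h_n)+r_n\quad\text{and}\quad r_n\le f_n.$$
The element $h=\sum h_n\in\Cu(A)$ satisfies $Nh\le g\le Nh+f_n$ for all $n$. By Lemma \ref{cancel}, $Nh=g$. Hence $h$ is continuous and not compact.

For the last statement, use Riesz decomposition and Lemma \ref{sort} to write
$$g=a_1+\cdots+a_L,\qquad e\ge a_1\ge\cdots\ge a_L\ge a_{L+1}=0.$$
Choose $d_k\ge0$ with $Nd_k=a_k-a_{k+1}$, and set $h=\sum_{k=1}^Lkd_k$. Then $Nh=g$, and $h\le\sum_k Nd_k=a_1\le e$.
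\end{proof}

\begin{cor}\label{ray}
For each $g>0$ in $G$, there is a homomorphism $\alpha:\mathbb Q\to G$ such that $\alpha(1)=g$, $\alpha(q)>0$ for $q>0$, and each $e>0$ dominates $\alpha(q)$ for all sufficiently small $q>0$.
\end{cor}

\begin{proof}
Set $g_0=g$. By Theorem \ref{div}, one can choose successively a multiple $N_n$ of $n$ and $g_n\in P$ with $N_ng_n=g_{n-1}$ and $g_n\le f_n$. Set $\alpha(1/(N_1\cdots N_n))=g_n$.
\end{proof}

Let us call such a map a \emph{ray through $g$}. Rays need not be unique.

\section{Torsion and comparison}

Recall that $\Cu(A)$ is almost unperforated if $(k+1)x\le ky$ implies $x\le y$.

\begin{thm}\label{torsion}
Let $p$ be a prime. The following are equivalent:
\begin{enumerate}
\item $\Cu(A)$ is almost unperforated;
\item if $x,y\in\Cu(A)$ are not compact and $px=py$, then $x=y$;
\item $G$ has no element of order $p$;
\item $G$ is torsion free.
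\end{enumerate}
\end{thm}

\begin{proof}
Assume (1), and let $x,y$ be as in (2). For $x'\ll x$, choose $e\ne0$ with $x'+e\le x$, and a multiple $m$ of $p$ with $x'\le me$. Then $(m+1)x'\le mx=my$, and so $x'\le y$. Hence $x\le y$, and by symmetry $x=y$.

Since $G=P-P$, (2) implies (3).

Assume (3), and let $(k+1)x\le ky$. By Proposition \ref{dense}, it is enough to show that $a\le y$ for each non-zero continuous $a\ll x$. Since $(k+1)a\ll ky$, there is a continuous $b\le y$ with $ka+a\le kb$. Set $g=\bar b-\bar a$. By \eqref{order}, $kg>0$. As $kg$ is an order unit, one has $mg>0$ for all sufficiently large $m$, and in particular $p^jg>0$ for some $j$. By Theorem \ref{div}, $p^jg=p^jw$ for some $w>0$. By (3), $g=w>0$, and therefore $a\le b\le y$. This proves (1).

Since (1) does not depend on $p$, it is also equivalent to (4).
\end{proof}

There is a quantitative form of this theorem. The following consequence of Section 2.2 of \cite{Rob13} holds in the Cuntz semigroup of any C*-algebra.
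\begin{enumerate}
\item[(C7)] Suppose that $0<\gamma<1$ and $d(z)\le\gamma d(y)$ for all functionals $d$. If $z'\ll z$, then $kz'\le ky$ for some $k\ge1$.
\end{enumerate}
For unital $A$, the radius of comparison $\mathrm{rc}(A)$ is the infimum of the numbers $r>0$ with the following property: $x\le y$ whenever $d(x)+r\le d(y)$ for all functionals $d$ with $d([1])=1$ (see \cite{BRTTW}). Call such functionals normalized. By simplicity, every other functional is a multiple of a normalized one, or is infinite on all non-zero elements.

\begin{thm}\label{radius}
Assume that $A$ is unital, and let $\alpha$ be any ray through $\overline{[1]}$. Then
$$\mathrm{rc}(A)=\inf\{q\in\mathbb Q:\ t<\alpha(q)\text{ for every torsion element } t\in G\},$$
where $\inf\emptyset=\infty$.
\end{thm}

\begin{proof}
A normalized functional $d$ is finite on continuous elements, and so defines a homomorphism $G\to\mathbb R$. This vanishes on torsion elements, and $d(\alpha(q))=q$.

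Let $q>q'>\mathrm{rc}(A)$ be rational. Let $t=x-y$ be a torsion element, with $x,y\in P$. Then $d(x)+q'=d(y+\alpha(q'))$ for all normalized $d$. So $x\le y+\alpha(q')$ in $\Cu(A)$, and $t<\alpha(q)$ by \eqref{order}.

Conversely, suppose that $t<\alpha(q)$ for all torsion elements $t$; in particular, $q>0$. Let $r>q$, and suppose that $d(x)+r\le d(y)$ for all normalized $d$. Let $a\ll x$ be continuous, and choose rationals $q<q_1<q_2<q_3<r$. The element $z=a+\alpha(q_3)$ is dominated by a multiple of $[1]$, and $d(z)+(r-q_3)\le d(y)$. So (C7) applies, and $k(a+\alpha(q_2))\le ky$ for some $k$. Since $a+\alpha(q_1)\ll a+\alpha(q_2)$, there is a continuous $b\le y$ with $k(a+\alpha(q_1))\le kb$. Hence
$$k(\bar b-\bar a-\alpha(q))>0.$$
By Theorem \ref{div}, $\bar b-\bar a-\alpha(q)=w-t$ with $w>0$ and $kt=0$. Then $\bar b-\bar a=w+(\alpha(q)-t)>0$, and so $a\le b\le y$. Thus $x\le y$, and $\mathrm{rc}(A)\le q$.
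\end{proof}

\section{Classification}

\subsection{An embedding theorem}

Recall that $\Cu(\Z)=\{0,1,2,\dots\}\sqcup(0,\infty]$. Write $n$ for an element of the first part, which consists of the compact elements, and $t'$ for an element of the second. One has $n+t'=(n+t)'$. Also, $t'\le n$ if and only if $t\le n$, and $n\le t'$ if and only if $n<t$. By Robert's theorem \cite{Rob12}, any $\Cu$-morphism from $\Cu(\Z)$ to the Cuntz semigroup of a unital C*-algebra of stable rank one, preserving the class of the unit, is induced by a unital homomorphism.

\begin{thm}\label{embed}
Assume that $A$ is unital. For each ray $\alpha$ through $\overline{[1]}$, there is a unital embedding $\Z\to A$ which induces $q'\mapsto\alpha(q)$ for rational $q>0$. In particular, $\Z$ embeds unitally in $A$.
\end{thm}

\begin{proof}
Define $\beta:\Cu(\Z)\to\Cu(A)$ by
$$\beta(n)=n[1]\quad\text{and}\quad\beta(t')=\sup\{\alpha(q):q\in\mathbb Q,\ 0<q<t\}.$$
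For rational $q>0$ and any $e\ne0$, one has $\beta(q')\le\alpha(q)\le\beta(q')+e$. So $\beta(q')=\alpha(q)$, by Lemma \ref{cancel}. On $(0,\infty]$, the map $\beta$ is additive and preserves increasing suprema. It also preserves $\ll$ there, since each $\alpha(q)$ is continuous.

The elements $n[1]+\alpha(q)$ and $\alpha(n+q)$ of $P$ have the same class in $G$, and so are equal. Hence $\beta$ is additive, and $\beta(n)\le\beta(t')$ for $n<t$. By Lemma \ref{cancel}, $\alpha(n)\le n[1]$, so $\beta$ preserves order. It preserves the remaining instances of $\ll$, since $n[1]$ is compact. Finally, an increasing sequence in $\Cu(\Z)$ which is not eventually constant can be interlaced with one in $(0,\infty]$. So $\beta$ is a $\Cu$-morphism, and Robert's theorem applies.
\end{proof}

\subsection{Classification theorem}\label{sec-clas}

By Theorem A of \cite{EHSSTW} (see also \cite{OAI1}), the following are equivalent for a simple separable nuclear non-elementary C*-algebra: finite nuclear dimension, $\Z$-stability, and almost unperforation of the Cuntz semigroup. Let us refer to this as the Toms--Winter theorem.

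\begin{thm}\label{main}
Let $A$ be a simple separable nuclear non-elementary C*-algebra of stable rank one. Let $A_0\subset A$ be a non-unital hereditary sub-C*-algebra with continuous scale, and let $p$ be a prime. The following are equivalent:
\begin{enumerate}
\item $A$ has finite nuclear dimension;
\item $\Kzero(\Mult(A_0))$ is torsion free;
\item $\Kzero(\Mult(A_0))$ has no element of order $p$;
\item $E\oplus E\cong F\oplus F$ implies $E\cong F$, for countably generated Hilbert $A$-modules $E$ and $F$ whose Cuntz classes are not compact.
\end{enumerate}
If $A$ is unital, they are also equivalent to
\begin{enumerate}
\item[(5)] for each $n$, any two unital embeddings $\Z\to\M_n(A)$ are approximately unitarily equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (1)--(4) follows from Proposition \ref{K0}, Theorem \ref{torsion}, (C1), and the Toms--Winter theorem. Since $\Z$ is strongly self-absorbing, $\Z$-stability implies (5) (see \cite{TW}).

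Suppose that $A$ is unital and $t\in G$ has order $p$. Let $\alpha$ be a ray through $\overline{[1]}$, and choose $n$ so large that $g:=\alpha(n/p)+t>0$. Let $\alpha_1$ be a ray through $g$. Then $q\mapsto\alpha(nq)$ and $q\mapsto\alpha_1(pq)$ are both rays through the class of the unit of $\M_n(A)$, and they differ at $q=1/p$. By Theorem \ref{embed}, they give two unital embeddings $\Z\to\M_n(A)$ which differ on the Cuntz semigroup. So (5) fails.
\end{proof}

For instance, the group $\Kzero(\Mult(A_0))$ associated with the algebra of \cite{Toms} has elements of every prime order, whereas the group associated with its $\Z$-stabilization has none.

The classification theorem of \cite{EN16} and \cite{EGLN} states that a simple separable KK-contractible C*-algebra $A$ with finite nuclear dimension and non-zero traces is an inductive limit of Razak algebras, and is determined by $(\mathrm T^+A,\Sigma A)$. Here $\mathrm T^+A$ is the cone of densely defined lower semicontinuous traces, and $\Sigma A$ is the set of traces of norm at most one. The theorem can now be given a K-theoretical hypothesis.

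\begin{cor}\label{cor-W}
Let $A$ be a simple separable nuclear KK-contractible C*-algebra of stable rank one, and let $A_0\subset A$ be a non-zero hereditary sub-C*-algebra with continuous scale. Then $A$ is an inductive limit of Razak algebras if, and only if, $\Kzero(\Mult(A_0)/A_0)$ has no element of order two. The algebras with this property are classified by $(\mathrm T^+A,\Sigma A)$. Moreover, $A_0\cong\W$ if, and only if, $\Kzero(\Mult(A_0))$ is totally ordered.
\end{cor}

\begin{proof}
The algebra $A$ is stably finite with $\Kzero(A)=0$. So it is stably projectionless, and it has non-zero traces. Since $\mathrm K_*(A_0)=0$, the six-term sequence gives $\Kzero(\Mult(A_0)/A_0)\cong\Kzero(\Mult(A_0))$. Limits of Razak algebras have nuclear dimension at most one, so the first two statements follow from Theorem \ref{main} and the classification theorem.

Let $u\in P$ be the class of $A_0$. Every densely defined lower semicontinuous trace $\tau$ of $A_0$ is bounded, since $\mathrm d_\tau$ is finite on continuous elements. A tracial state gives a state of $(G,u)$, and is determined by it, by Proposition \ref{dense}. If $G$ is totally ordered, then it is torsion free and has a unique state. So $A_0$ is classifiable and has the invariant of $\W$. Conversely, $\Cu(\W)=[0,\infty]$, and in this case $G=\mathbb R$.
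\end{proof}

\subsection{Tensor products}

In \cite{EN16}, classifiable algebras are obtained by tensoring with $\W$. Divisibility shows that neither factor has to be regular.

\begin{thm}\label{tensor}
Let $A$ and $B$ be simple separable nuclear non-elementary C*-algebras, and assume that $A$ has stable rank one. Assume that either
\begin{enumerate}
\item[(a)] $B$ is unital and has stable rank one, or
\item[(b)] $\mathrm T^+B$ is a single ray.
\end{enumerate}
Then $A\otimes B$ has finite nuclear dimension.
\end{thm}

\begin{proof}
The conclusion is invariant under stable isomorphism. So one may assume that the class $u$ of $A$ belongs to $P$ and, in case (b), that the traces of $B$ are bounded. In both cases, the tracial states $\mathrm T(B)$ form a compact base of $\mathrm T^+B$. By Haagerup's theorem \cite{Haa}, the non-trivial functionals on $\Cu(B)$ are the multiples of the $\mathrm d_\tau$, $\tau\in\mathrm T(B)$.

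The algebra $B$ has uniform property $\Gamma$. In case (b), this holds because its tracial von Neumann algebra is the hyperfinite $\mathrm{II}_1$ factor. In case (a), the uniform tracial ultrapower of $B$ has real rank zero by \cite{Fu}, and this implies uniform property $\Gamma$ by \cite{OAI2}. Hence $B$ is uniformly McDuff (Theorem 4.6 of \cite{CETW}). By central surjectivity \cite{CETWW} and the projectivity of matrix cones, one obtains the following: for any $n$ and $\delta>0$, there is a contractive order zero map $\psi:\M_n\to B$, commuting in norm with any given finite set to within any given tolerance, such that
\begin{equation}\label{large}
\tau(\psi(1))>1-\delta,\quad\tau\in\mathrm T(B).
\end{equation}

Let $x,c\in(A\otimes B)^+$ with $\|x\|\le1$ and $c\ne0$. Let $\mathcal F\subset A\otimes B$ be finite, and let $\eps>0$ and $n$ be given. Let us construct a contractive order zero map $\phi:\M_n\to A\otimes B$ such that $\|[\phi(z),f]\|<\eps$ for all contractions $z$ and all $f\in\mathcal F$, and
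\begin{equation}\label{goal}
(x^2-x\phi(1)x-\eps)_+\precsim c.
\end{equation}
This is tracial $\Z$-absorption in the sense of \cite{AGJP}, where it is shown to imply almost unperforation of the Cuntz semigroup. The Toms--Winter theorem will then complete the proof.

By Kirchberg's slice lemma (Lemma 4.1.9 of \cite{Ror}), there are non-zero $a\in A^+$ and $b\in B^+$ with $a\otimes b\precsim c$. By Lemma \ref{small} and Theorem \ref{div}, there are $N$ and $h\in P$ with
$$Nh=u\quad\text{and}\quad h\le[a].$$
Set $\kappa=\inf\{\mathrm d_\tau(b):\tau\in\mathrm T(B)\}>0$ and $\delta=\kappa\eps/(8N)$.

Choose positive contractions $e_A\in A$ and $e_B\in B$ with $\|x-(e_A\otimes e_B)x\|<\eps/4$, where $e_A$ is taken from an approximate unit in which each term is a unit for the preceding ones. Approximate $\mathcal F$ by sums of elementary tensors. Then, for a sufficiently late term $g$ of this approximate unit and a sufficiently central $\psi$ satisfying \eqref{large}, the map $\phi(z)=g\otimes\psi(z)$ satisfies the commutator estimate.

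Set $r_0=e_B(1-\psi(1))e_B$ and $r=[(r_0-\eps/2)_+]$. Since $ge_A=e_A$,
$$\|(x^2-x\phi(1)x)-x(e_A^2\otimes r_0)x\|<\eps/2.$$
So the class of the left side of \eqref{goal} is at most $u\otimes r$. By \eqref{large}, $\tau(r_0)<\delta$, and therefore
$$N\,\mathrm d_\tau((r_0-\eps/4)_+)\le 4N\delta/\eps\le\tfrac12\mathrm d_\tau(b),\quad\tau\in\mathrm T(B).$$
By (C7), $kNr\le k[b]$ in $\Cu(B)$ for some $k$. Use Theorem \ref{div} once more to write $h=kh_1$. Then, in $\Cu(A\otimes B)$,
$$u\otimes r=h_1\otimes kNr\le h_1\otimes k[b]=h\otimes[b]\le[a\otimes b]\le[c],$$
which proves \eqref{goal}.
\end{proof}

\begin{cor}
Let $A$ and $B$ be as in Theorem \ref{tensor}, and assume that one of them is KK-contractible. Then $A\otimes B$ is an inductive limit of Razak algebras. In particular, $A\otimes A\cong\W$ for every simple separable nuclear KK-contractible C*-algebra $A$ of stable rank one with a unique tracial state and no unbounded traces.
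\end{cor}

\begin{proof}
The algebra $A\otimes B$ is simple and KK-contractible, and has non-zero traces. By Theorem \ref{tensor}, the classification theorem applies to it. In the second statement, $A\otimes A$ has a unique tracial state and no unbounded traces, and so has the invariant of $\W$.
\end{proof}

\end{document}
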